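\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bT}{\mathbf T}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\dr}{\operatorname{dr}}
\newcommand{\sr}{\operatorname{sr}}
\newcommand{\RR}{\operatorname{RR}}
\newcommand{\ls}{\ell_{\mathrm s}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
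\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Stratification and nuclear dimension]{Stratification and Nuclear Dimension\\ of the $C^*$-Algebras of Connected Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $C^*$-algebra of a connected locally compact group is nuclear, but it need not be of type~I and its primitive spectrum is usually far from Hausdorff. We prove that it always has finite nuclear dimension, and that the same holds for almost connected groups. To do so we place the spectrum inside that of a larger group built from an algebraic one, cut it into strata lying over finite-dimensional Hausdorff spaces, and repeat the operation in the fibers a bounded number of times. For connected amenable groups, we show that the decomposition rank is finite exactly when the growth is polynomial. As an application, we compute the real rank for all connected groups, and we answer Rieffel's question on the stable rank for all simply connected solvable Lie groups, with no type~I assumption.
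\end{abstract}

\subjclass[2020]{22D25; 46L05; 46L85; 22E27}

\maketitle

\section{Introduction}

Let $G$ be a connected locally compact group. By a theorem of Connes~\cite{Connes}, its full $C^*$-algebra $C^*(G)$ is nuclear, whether or not $G$ is amenable. This means that the identity of $C^*(G)$ factors approximately through finite-dimensional algebras by completely positive contractions. The nuclear dimension $\dn$ of Winter and Zacharias~\cite{WZ} and the decomposition rank $\dr$ of Kirchberg and Winter~\cite{KW} measure how complicated these factorizations have to be. For abelian $G$, both are the dimension of the dual group. Finite nuclear dimension is the regularity hypothesis in the classification of simple nuclear $C^*$-algebras~\cite{CETWW}, and it has strong consequences for non-simple algebras too. One is led to ask whether $C^*(G)$ always has finite nuclear dimension.

For discrete groups the corresponding problem has received much attention. Finiteness was proved for finitely generated nilpotent groups by Eckhardt and McKenney~\cite{EM}, for virtually nilpotent ones by Eckhardt, Gillaspy and McKenney~\cite{EGM}, who bound the decomposition rank, and for virtually polycyclic groups by Eckhardt and Wu~\cite{EW}. For connected nilpotent Lie groups it follows from the composition series attached to Pedersen's stratification of the dual, see~\cite{BBL,Pedersen}. That argument needs subquotients with continuous trace, so it cannot leave the class of type~I groups. To our knowledge the question was open already for solvable Lie groups.

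Two older problems meet the same obstacle. Rieffel~\cite[Question~4.14]{Rieffel83} asked how to read the stable rank $\sr C^*(G)$ from the structure of a Lie group $G$, and Kaniuth~\cite{Kaniuth} began the same study for the real rank $\RR C^*(G)$. Sudo and Takai found the stable rank for simply connected nilpotent groups, then for simply connected solvable groups of type~I \cite{ST95,ST97}, and Sudo obtained estimates for other groups of type~I \cite{Sudo97,Sudo99}. The real rank was computed for connected nilpotent groups by Archbold and Kaniuth~\cite{AK} and for exponential groups by I.~and D.~Belti\c t\u a~\cite{BBrank}. Outside type~I, we only know of computations for particular families, such as the Mautner and Dixmier groups.

Our starting point is the method by which Cren~\cite{Cren} stratifies the Helffer--Nourrigat cone. He realizes this singular space of representations inside the dual of one auxiliary group, where algebraic geometry provides finitely many Hausdorff strata, and he obtains a finite composition series by restricting them. We apply this idea to $\Prim(G)$, the primitive spectrum of $C^*(G)$. The auxiliary group is now built from an algebraic hull of $G$, and the strata come from Rosenlicht's theorem. A stratum is no longer Hausdorff, but it maps to a finite-dimensional Hausdorff space, with fibers that sit in the spectra of smaller groups of the same kind. We can therefore start again in each fiber. The cost of the whole process is recorded by an integer $\ell$, the \emph{length}. It adds up over the strata, and it is multiplied by $k+1$ when one passes to the fibers over a space of dimension~$k$. The \emph{strict length} $\ls$ only allows the second operation, see Definition~\ref{Def:Length}. Set $c(n)=((2n+2)!)^4$.

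\begin{thm}[stratification of the primitive spectrum]\label{Thm:Strat}
Let $G$ be a Lie group of dimension $n$ with finitely many connected components. Then $\ell(\Prim(G))\le c(n)$. If $G$ has polynomial growth, then $\ls(\Prim(G))\le c(n)$.
\end{thm}

The points reached at the end of the process correspond to simple subquotients of $C^*(G)$, and Poguntke~\cite{Poguntke} identified those for connected $G$. This lets us answer the question above.

\begin{thm}\label{Thm:Nuc}
The $C^*$-algebra of every almost connected locally compact group $G$ has finite nuclear dimension. More precisely, if $K$ is a compact normal subgroup such that $G/K$ is a Lie group of dimension $n$, then $\dn C^*(G)<2c(n+1)$.
\end{thm}

The strict length controls the decomposition rank. The next statement is the counterpart for connected groups of the theorem of~\cite{EGM}, together with its converse. Strong quasidiagonality was characterized in~\cite{BBqd} for simply connected solvable Lie groups of type~I.

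\begin{thm}\label{Thm:Dr}
For a connected amenable locally compact group $G$, the following are equivalent:
\begin{enumerate}
\item $C^*(G)$ has finite decomposition rank;
\item every quotient of $C^*(G)$ is quasidiagonal;
\item $G$ has polynomial growth.
\end{enumerate}
\end{thm}

Finally, Theorem~\ref{Thm:Nuc} can replace the type~I hypothesis in the computation of the ranks.

\begin{thm}\label{Thm:Ranks}
Let $G$ be a non-compact connected locally compact group, and let $r$ be the dimension of the space of continuous homomorphisms $G\to\R$. Then
\[
\RR C^*(G)=\max(1,r),\qquad \lfloor r/2\rfloor+1\le \sr C^*(G)\le\max\bigl(2,\lfloor r/2\rfloor+1\bigr).
\]
If $G$ is a simply connected solvable Lie group of dimension at least $2$, the last inequality is an equality.
\end{thm}

For compact groups the two ranks are $0$ and $1$. The real rank is thus known for all connected groups, and the stable rank whenever $r\ge2$. For $r\le1$ the stable rank is $1$ or $2$. Both values occur, and we do not decide between them for a general connected group. We have not tried to optimize~$c(n)$.

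Several ingredients are borrowed. Algebraic hulls were used in this context by Puk\'anszky~\cite{Pukanszky}, and the induction through stabilizers goes back to Dixmier~\cite{Dixmier57}. Bounding the nuclear dimension of a group algebra fiber by fiber is the strategy of~\cite{EGM,EM}. Reducing the stable rank to the finite-dimensional representations is the strategy of~\cite{ST97}, which rests on Nistor's work~\cite{Nistor}. Our contribution is a class of groups that is preserved by the induction, on which the number of strata is uniformly bounded, and a rank estimate that works without type~I.

Section~\ref{Sec:Length} defines the length and relates it to the nuclear dimension. Section~\ref{Sec:Examples} illustrates it on three groups. Theorem~\ref{Thm:Strat} is proved in Section~\ref{Sec:Strat}, Theorems~\ref{Thm:Nuc} and~\ref{Thm:Dr} in Section~\ref{Sec:Nuc}, and Theorem~\ref{Thm:Ranks} in Section~\ref{Sec:Ranks}.

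\subsection*{Conventions and notations}
Lie groups are real and second countable, and gothic letters denote Lie algebras. Bold letters denote linear algebraic groups over $\R$. A group $G$ is almost connected if $G/G^0$ is compact. It then has arbitrarily small compact normal subgroups whose quotients are Lie groups with finitely many components. A Lie group is of \emph{type~R} if all the eigenvalues of all the operators $\Ad(g)$ have modulus one. When there are finitely many components, this is equivalent to polynomial growth \cite{Guivarch,Jenkins}. The \emph{rank} of a compactly generated abelian Lie group is the dimension of its dual.

A \emph{base} is a second countable locally compact Hausdorff space, and $\dim$ is the covering dimension. The quotient of a base by a finite group is a base of the same dimension. For a locally closed set $Y\subset\Prim(A)$, we write $A_Y$ for the associated subquotient of the $C^*$-algebra $A$. We write $A^+$ for $A$ with a new unit adjoined, $\K$ for the compact operators and $\mathcal Z$ for the Jiang--Su algebra.

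\section{Iterated stratifications}\label{Sec:Length}

\subsection{Generalities on nuclear dimension and length}

One has $\dn A<m$ if the identity of $A$ is a pointwise limit of maps
\[
A\xrightarrow{\ \psi\ }F_1\oplus\dots\oplus F_m\xrightarrow{\ \varphi\ }A,
\]
where the $F_i$ are finite-dimensional, $\psi$ is a completely positive contraction, and each $\varphi|_{F_i}$ is a completely positive contraction of order zero, i.e., preserving orthogonality. One has $\dr A<m$ if moreover $\varphi$ can be taken contractive.

We use the following facts from~\cite{KW,WZ}. Bounds on either invariant pass to quotients, hereditary subalgebras, matrix algebras and $c_0$-direct sums. Both invariants are preserved by Morita equivalence of separable algebras. Finite decomposition rank implies quasidiagonality. For a closed ideal $I$,
\begin{equation}\label{Eq:Ext}
\dn A+1\le(\dn I+1)+(\dn A/I+1).
\end{equation}

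A continuous map $f$ from $\Prim(A)$ to a base $X$ makes $A$ a $C_0(X)$-algebra with fibers $A_x=A_{f^{-1}(x)}$. The functions $x\mapsto\|a(x)\|$ are then upper semicontinuous. The next lemma is due to Carri\'on~\cite{Carrion}, see also~\cite{HW}. We include the argument.

\begin{lem}\label{Lem:Fibers}
If $\dim X\le k$ and $\dn A_x<m$ for all $x$, then $\dn A<(k+1)m$. The same holds for the decomposition rank.
\end{lem}

\begin{proof}
Fix $\varepsilon>0$ and a finite set $\mathcal F\subset A$, which we may assume to be supported over a compact set $X_0$. For $x\in X_0$, choose maps $\psi_x,\varphi_x$ as above for $A_x$, with error less than $\varepsilon$ on the image of $\mathcal F$. Order zero contractions on finite-dimensional algebras lift to order zero contractions~\cite{KW}. Lifting on each of the $m$ summands gives a map $\widetilde\varphi_x$ with values in $A$. For $y$ in a neighborhood $O_x$ of $x$, we have
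\[
\bigl\|\bigl(\widetilde\varphi_x\psi_x(a(x))-a\bigr)(y)\bigr\|<\varepsilon\quad(a\in\mathcal F),\qquad \|\widetilde\varphi_x(1)(y)\|<\|\varphi_x(1)\|+\varepsilon.
\]
Choose finitely many non-negative functions $h_i\in C_c(O_{x_i})$, with sum at most $1$ and equal to $1$ on $X_0$, which split into $k+1$ families of functions with disjoint supports. Put $\psi(a)=\bigoplus_i\psi_{x_i}(a(x_i))$ and $\varphi=\sum_ih_i\widetilde\varphi_{x_i}$. Then $\|\varphi\psi(a)-a\|\le\varepsilon$ on $\mathcal F$, and $\varphi$ splits into $(k+1)m$ order zero contractions. If the $\varphi_x$ are contractive, then $\|\varphi\|\le1+\varepsilon$ and we rescale.
\end{proof}

We turn these two estimates into a definition.

\begin{mydef}\label{Def:Length}
Let $\mathcal L_1\subset\mathcal L_2\subset\cdots$ be the smallest increasing sequence of classes of topological spaces with the following properties.
\begin{itemize}
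\item[(L1)] Discrete spaces, including the empty one, belong to $\mathcal L_1$.
\item[(L2)] If $\Pi$ has a continuous map to a base of dimension at most $k$ with all fibers in $\mathcal L_m$, then $\Pi\in\mathcal L_{(k+1)m}$.
\item[(L3)] If $U\subset\Pi$ is open, $U\in\mathcal L_m$ and $\Pi\setminus U\in\mathcal L_{m'}$, then $\Pi\in\mathcal L_{m+m'}$.
\end{itemize}
The \emph{length} $\ell(\Pi)$ is the least $m$ with $\Pi\in\mathcal L_m$, or $\infty$ if there is none. The \emph{strict length} $\ls(\Pi)$ is defined in the same way from (L1) and (L2) alone.
\end{mydef}

Each rule restricts to subspaces, so neither length increases when we pass to a subspace. By (L2) with $k=0$, the length or strict length of a countable topological disjoint union is the supremum over the pieces.

\begin{prop}\label{Prop:LengthDim}
Let $A$ be a separable $C^*$-algebra. If its simple subquotients have nuclear dimension at most $1$, then $\dn A+1\le2\ell(\Prim A)$. If they have decomposition rank at most $1$, then $\dr A+1\le2\ls(\Prim A)$.
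\end{prop}

\begin{proof}
The hypothesis passes to subquotients. Let $\mathcal M_m$ be the class of spaces $\Pi$ such that $\dn A<2m$ for all $A$ satisfying the hypothesis and $\Prim A\cong\Pi$. These classes satisfy (L1), because an algebra with discrete primitive spectrum is a $c_0$-sum of simple algebras. They satisfy (L2) by Lemma~\ref{Lem:Fibers} and (L3) by~\eqref{Eq:Ext}. Hence $\mathcal L_m\subset\mathcal M_m$. The second statement is proved in the same way.
\end{proof}

\subsection{The Mackey--Green method}

Let $Q$ be a Lie group and $\sigma$ a Borel $2$-cocycle on $Q$ with values in $\T$. We denote by $Q_\sigma$ the associated central extension, which is a Lie group. The twisted algebra $C^*(Q,\sigma)$ is the direct summand of $C^*(Q_\sigma)$ on which $\T$ acts by its identity character. We write $\Prim(Q,\sigma)$ for its primitive spectrum.

Let now $N$ be a closed normal subgroup of a Lie group $P$. The restriction to $N$ of an irreducible representation of $P$ has as its support the closure of an orbit in $\Prim(N)$. This defines a continuous map from $\Prim(P)$ to the space of quasi-orbits, in which two points of $\Prim(N)$ are identified if their orbits have the same closure~\cite{Green}. An invariant locally closed set $Y\subset\Prim(N)$ is a union of quasi-orbits, and we write $\Prim(P\,|\,Y)$ for its preimage. It is open if $Y$ is open. If $Y$ is closed, it comes from the representations whose restriction to $N$ is supported in $Y$.

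\begin{thm}\label{Thm:Mackey}
With these notations, the following hold.
\begin{enumerate}
\item A continuous invariant map $f$ from $Y$ to a base induces a continuous map on $\Prim(P\,|\,Y)$, with fibers $\Prim(P\,|\,f^{-1}(x))$.
\item Suppose that $N$ is of type~I and that $\pi\in\widehat N$ has a locally closed orbit, with stabilizer $P_\pi$. Then for some cocycle $\sigma$ there are homeomorphisms
\[
\Prim(P\,|\,P\pi)\cong\Prim(P_\pi\,|\,\pi)\cong\Prim(P_\pi/N,\sigma),
\]
induced by Morita equivalences of the corresponding algebras.
\item If $N$ has finite index and $Y$ is an orbit of closed points, then $\Prim(P\,|\,Y)$ is finite and discrete.
\end{enumerate}
\end{thm}

\begin{proof}
Item (1) holds because $f$ factors through the quasi-orbit space of $Y$. Item (2) is Green's form of Mackey's theory \cite[Theorems~17 and~18]{Green}. In (3), the algebra is a twisted crossed product of a finite sum of simple algebras by a finite group. After stabilization it is an ordinary crossed product~\cite{PR}, hence a finite sum of simple algebras~\cite{Rieffel80}.
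\end{proof}

\section{Examples of iterated stratifications for groups}\label{Sec:Examples}

The three groups below show the phenomena that the general construction has to handle.

\begin{ex}[Heisenberg group]
For the Heisenberg group of dimension $2k+1$, the central character maps the dual to $\R$. The fiber over $0$ is $\R^{2k}$ and the other fibers are points. The strict length is thus at most $2(2k+1)$.
\end{ex}

\begin{ex}[$ax+b$ group]
The dual consists of two open points and a closed line, so its length is at most $3$. The open points are not closed. In a space of finite strict length all points are closed, so rule (L3) cannot be avoided here.
\end{ex}

\begin{ex}[Mautner group]\label{Ex:Mautner}
Let $G=\C^2\rtimes\R$, where $t$ acts by $(e^{it},e^{i\theta t})$ with $\theta$ irrational. The generic orbits in the dual of $\C^2$ are not locally closed, so Theorem~\ref{Thm:Mackey}(2) does not apply. Embed $G$ in $E=\C^2\rtimes\R^2$, which covers the algebraic group $\C^2\rtimes\T^2$, and put $B=E/G\cong\R$. Then $C^*(G)$ is Morita equivalent to $C_0(B)\rtimes E$, and the $E$-orbits in the dual of $\C^2$ form a closed quadrant. Over an interior point we find the simple algebra $C_0(B)\rtimes\Z^2$. The fibers of the spectrum are circles over the edges and a line over the vertex. Hence $\ls(\Prim(G))\le6$.
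\end{ex}

\section{Stratification of the primitive spectrum of a Lie group}\label{Sec:Strat}

\subsection{Algebraic models}

We first isolate the features of the pair $(E,B)$ of Example~\ref{Ex:Mautner} that survive when $E$ is replaced by a stabilizer.

\begin{mydef}
A \emph{model of size $(d,b)$} is a Lie group $E$ of dimension at most $d$, together with
\begin{itemize}
\item a homomorphism $p\colon E\to\bG(\R)$ which is a local isomorphism, and whose kernel $\Gamma$ is finitely generated abelian of rank at most $b$;
\item an affine action of $E$ on a real affine space $B$ of dimension at most $b$, whose linear part has finite image.
\end{itemize}
Let $W$ be the vector space of real affine functions on $B$, which contains the constants $2\pi\Z$. The \emph{group of the model} is $P(E)=(W/2\pi\Z)\rtimes E$.
\end{mydef}

The group $p(E)$ is open, hence of finite index, in $\bG(\R)$. Thus $\Gamma E^0$ has finite index in $E$. We always replace $\bG$ by the Zariski closure of $p(E)$, so that $E$ and $\bG$ preserve the same subspaces of $\fe$.

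The constants form a central circle $\T\subset P(E)$. The characters of $W/2\pi\Z$ extending the identity character of $\T$ are the maps $w\mapsto e^{iw(x)}$, $x\in B$. Therefore $C_0(B)\rtimes E$ is a quotient of $C^*(P(E))$.

We will use the following classical fact twice. An irreducible subgroup of $\mathrm{GL}_k(\R)$ whose elements only have eigenvalues of modulus one preserves a Euclidean norm. Indeed, its linear span is a simple algebra, on which the trace form is non-degenerate. The traces of the elements of the group are bounded, so the group is bounded.

\begin{prop}\label{Prop:Model}
Let $G$ be a Lie group of dimension $n$ with finitely many components. There is a model $E$ of size $(2n,2n)$ such that $\Prim(G)$ is homeomorphic to a closed subset of $\Prim(P(E))$. If $G$ is of type~R, then $E$ can be chosen of type~R.
\end{prop}

\begin{proof}
There is a finite subgroup $F\subset G$ meeting every component~\cite{Lee}. Let $H$ be the universal cover of $G^0$. Then $G$ is a quotient of $H\rtimes F$.

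By Ado's theorem, $\fg$ has a faithful finite-dimensional representation in which its center acts by nilpotent operators. We integrate it to $H$ and induce it to $H\rtimes F$. The differential of the result still has these two properties. Let $\bH$ be the Zariski closure of the image of $H$. It is connected, $F$ acts on it by conjugation, and its Lie algebra has derived algebra $[\fg,\fg]$, see \cite[Section~7]{Borel}. Let $\bT_0$ be the maximal torus of its center. An element of $\fg\cap\mathfrak t_0$ is both nilpotent and semisimple, hence zero. So $\fg$ is an ideal of $\fe=\operatorname{Lie}(\bH/\bT_0)$ containing $[\fe,\fe]$.

We check that $\dim\fe\le2n$. Write a Levi decomposition $\bH=\mathbf U\rtimes\mathbf S\bT$, with $\mathbf U$ unipotent, $\mathbf S$ semisimple and $\bT$ a torus commuting with $\mathbf S$. The abelianization of $\bH$ is the product of a torus isogenous to $\bT$ and a vector group $\mathbf U'$. The image of $H$ in $\mathbf U'(\R)$ is a Zariski dense linear subspace, so $\dim\mathbf U'\le\dim\fg/[\fg,\fg]$. This gives
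\[
\dim\mathbf U+\dim\mathbf S=\dim[\fg,\fg]+\dim\mathbf U'\le n.
\]
The identity component of the kernel of $\bT\to\mathrm{GL}(\operatorname{Lie}\mathbf U)$ is central, so it lies in $\bT_0$. The image is a torus of dimension at most $\dim\mathbf U\le n$. The bound follows.

Let $E^0$ be the simply connected group with Lie algebra $\fe$. Put $E=E^0\rtimes F$ and $\bG=(\bH/\bT_0)\rtimes F$. The kernel of $E\to\bG(\R)$ is the fundamental group of $\bG(\R)^0$, which is finitely generated abelian of rank at most $2n$. As $E^0$ is simply connected, $H$ is a closed normal subgroup of it and $B=E^0/H$ is a vector group. The action of $E$ on $B=E/(H\rtimes F)$ is affine, and its linear part factors through $F$. We have obtained a model. By Green's imprimitivity theorem, $C^*(H\rtimes F)$ is Morita equivalent to $C_0(B)\rtimes E$, which gives the embedding.

Suppose that $G$ is of type~R. Since $H$ acts trivially on $\fe/\fg$, its eigenvalues on $\fe$ have modulus one. It therefore preserves a flag of subspaces of $\fe$ and a Euclidean norm on each successive quotient. These conditions pass to the Zariski closure, hence to $E^0$. Every element of $E$ has a power in $E^0$, so $E$ is of type~R.
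\end{proof}

\subsection{Stratification of an affine action}

The next lemma takes the place of Pedersen's stratification. What matters is that the number of strata only depends on the dimension of the space.

\begin{lem}\label{Lem:Rosenlicht}
Let $\bG$ act algebraically by affine maps on a real affine space $\mathcal A$ of dimension $k$, and let $G_1$ be an open subgroup of $\bG(\R)$. There are $G_1$-invariant open sets
\[
\varnothing=U_0\subset U_1\subset\dots\subset U_{k+1}=\mathcal A
\]
and continuous invariant maps $f_j$ from $\Omega_j=U_j\setminus U_{j-1}$ to bases of dimension at most $k$, such that each $G_1$-orbit in $\Omega_j$ is open in the fiber of $f_j$ containing it. If $G_1$ acts by Euclidean isometries, a single stratum is enough.
\end{lem}

\begin{proof}
By Rosenlicht's theorem~\cite{Rosenlicht}, a complex variety with an action of an algebraic group has a dense invariant open subset with a morphism whose fibers are the orbits. (For a reducible variety, remove the intersections of the components and apply the theorem to a component and its stabilizer.) Shrinking this subset, we can take the target to be affine. Apply this to $\mathcal A_\C$, then to the complement of the open set obtained, and so on. The dimension drops each time, so there are at most $k+1$ steps. We intersect the resulting strata with $\mathcal A$ and get semi-algebraic maps $f_j\colon\Omega_j\to\C^{N_j}$. The closure of $f_j(\Omega_j)$ is a semi-algebraic base of dimension at most $k$. The fiber through $x$ is the set of real points of the complex orbit of $x$. The orbit map from $G_1$ to this manifold is a submersion, so its image is open.

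The image of $G_1$ in the affine group is open in the real points of an algebraic group, hence closed. If it consists of isometries, it acts properly and $\mathcal A/G_1$ is a base. By the slice theorem this base is locally the quotient of some $\R^j$, $j\le k$, by a compact linear group. Polynomial invariants identify such a quotient with a semi-algebraic set of dimension at most $k$.
\end{proof}

Let $E$ be a model and let $\fu\subset\fe$ be the Lie algebra of the unipotent radical of $\bG$. We put
\[
\fu_0=\{X\in\fu:\ X\text{ acts trivially on }B\}.
\]
This is an $E$-invariant ideal. Since $E^0$ acts on $B$ by translations, we have $[\fe,\fu]\subset\fu_0$, so $\fe/\fu_0$ is reductive.

An $E$-invariant subspace $\fv\subset\fu_0$ is the Lie algebra of a normal unipotent subgroup $\mathbf V$ of $\bG$. The identity component $V$ of $p^{-1}(\mathbf V(\R))$ is closed, and $p$ maps it isomorphically onto the simply connected group $\mathbf V(\R)$. It acts trivially on $B$, so it is normal in $P(E)$. The group $E/V$, with its map to $(\bG/\mathbf V)(\R)$, is a model with the same $\Gamma$ and $B$.

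If $\fv$ is abelian, we identify $\widehat V$ with $\fv^*$. The stabilizer $E_\xi=p^{-1}(\bG_\xi(\R))$ of $\xi\in\fv^*$ is a model with the same $\Gamma$ and $B$, and the stabilizer of $\xi$ in $P(E)$ is $P(E_\xi)$. The group $E^\xi=E_\xi/\exp(\ker\xi)$ is again such a model, and
\begin{equation}\label{Eq:Descent}
\Prim(P(E_\xi)\,|\,\xi)\subset\Prim\bigl(P(E^\xi)\bigr).
\end{equation}

\begin{cor}\label{Cor:Step}
Let $E$ be a model of size $(d,b)$, let $\fv\subset\fu_0$ be an $E$-invariant abelian subalgebra, and let $\mathcal A\subset\fv^*$ be an invariant affine subspace. Then
\[
\ell\bigl(\Prim(P(E)\,|\,\mathcal A)\bigr)\le(d+1)^2\sup_{\xi\in\mathcal A}\ell\bigl(\Prim(P(E_\xi)\,|\,\xi)\bigr).
\]
If $E$ acts on $\mathcal A$ by Euclidean isometries, the same holds for $\ls$.
\end{cor}

\begin{proof}
Use (L3) for the at most $d+1$ strata of Lemma~\ref{Lem:Rosenlicht}, then (L2) for the maps induced by the $f_j$. A fiber of $f_j$ is a countable disjoint union of relatively open orbits, and these are locally closed in $\fv^*$. We conclude by Theorem~\ref{Thm:Mackey}(1) and~(2). In the isometric case (L3) is not used.
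\end{proof}

\subsection{The reductive case}

The induction will stop at twisted algebras of groups with reductive Lie algebra. We say that a Lie group is \emph{virtually abelian of rank at most $\rho$} if it has an open normal subgroup of finite index which is compactly generated abelian of rank at most $\rho$. This property passes to open subgroups of finite index.

\begin{lem}\label{Lem:Abelian}
If $Q$ is virtually abelian of rank at most $\rho$, then $\ls(\Prim(Q,\sigma))\le\rho+1$ for every cocycle $\sigma$.
\end{lem}

\begin{proof}
Let $M$ be an abelian subgroup as in the definition. By \cite{BK,Green}, the space $Y=\Prim(M,\sigma)$ is homeomorphic to the dual of the closed subgroup
\[
\{x\in M:\ \sigma(x,y)=\sigma(y,x)\text{ for all }y\in M\}.
\]
It is therefore a manifold of dimension at most $\rho$. It is open and closed in $\Prim(M_\sigma)$, and $Q_\sigma$ acts on it through the finite group $Q/M$. By Theorem~\ref{Thm:Mackey}(1) and~(3), $\Prim(Q,\sigma)$ maps to the base $Y/Q$ with discrete fibers.
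\end{proof}

\begin{lem}\label{Lem:Reductive}
Let $S$ be a closed connected semisimple normal subgroup of a Lie group $Q$. Suppose that $Q/S$ is virtually abelian of rank at most $\rho$. Then for every cocycle $\sigma$,
\[
\ls(\Prim(Q,\sigma))\le(\dim S+1)(\rho+1).
\]
\end{lem}

\begin{proof}
Let $\widetilde S$ be the universal cover of $S$ and $Z$ its center. Let $K\subset\widetilde S$ be the preimage of a maximal compact subgroup of $\widetilde S/Z$. We use two theorems of Harish-Chandra~\cite{HC}. First, $\widetilde S$ is liminal, so the points of its dual are closed. Second, only finitely many irreducible unitary representations have a given infinitesimal character and contain a given irreducible representation of $K$.

Let $k$ be the rank of $\fs_\C$. The infinitesimal and central characters define a map
\[
f\colon\Prim(\widetilde S)\to X=\C^k\times\widehat Z,\qquad\dim X\le3k\le\dim S.
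\]
This map is continuous. Indeed, if $D$ belongs to $Z$ or to the center of the enveloping algebra, the scalar $\pi(D)$ equals $\langle\pi(Dg)v,v\rangle/\langle\pi(g)v,v\rangle$ for any test function $g$ and vector $v$ making the denominator non-zero. When $\pi_i\to\pi$, a vector state of $\pi$ is a weak$^*$ limit of vector states of the $\pi_i$, after passing to a subnet.

The fibers of $f$ are discrete. To see this, fix $\zeta\in\widehat Z$. Since $K/Z$ is compact, the projection onto a $K$-type is a multiplier of the quotient of $C^*(\widetilde S)$ on which $Z$ acts by $\zeta$. The representations containing this $K$-type thus form an open subset of each fiber over $\zeta$. These open subsets are finite, they cover the fiber, and their points are closed.

Let $N$ be the preimage of $S$ in $Q_\sigma$. Its Lie algebra is $\R\oplus\fs$, so $N$ is a quotient of $\T\times\widetilde S$ and is of type~I. The part $Y$ of $\widehat N$ over the identity character of $\T$ is a closed subset of the dual of $\widetilde S$. The group $Q_\sigma$ acts on $Y$ and $X$ through the finite group $\operatorname{Aut}(\fs)/\operatorname{Int}(\fs)$, and $f$ is equivariant. We get an invariant map $Y\to X/Q$ with discrete fibers. By Theorem~\ref{Thm:Mackey}(1) and~(2), each fiber of $\Prim(Q,\sigma)\to X/Q$ is a countable disjoint union of spaces $\Prim(Q_\pi/S,\sigma')$, where $Q_\pi$ is open of finite index in $Q$. Lemma~\ref{Lem:Abelian} applies to them.
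\end{proof}

\begin{cor}\label{Cor:Terminal}
Let $E$ be a model of size $(d,b)$ and let $U_0\subset E$ be the connected subgroup with Lie algebra $\fu_0$. If $\pi\in\widehat{U_0}$ is fixed by $E$, then
\[
\ls\bigl(\Prim(P(E)\,|\,\pi)\bigr)\le\beta(d):=(d+1)(d+2b+1).
\]
\end{cor}

\begin{proof}
The group $N=\T\times U_0$ is connected nilpotent, hence liminal. The part of its dual over $\pi$ is the closed discrete set $\Z\times\{\pi\}$, and $P(E)$ fixes each of its points. By Theorem~\ref{Thm:Mackey}, our space is a countable disjoint union of spaces $\Prim(Q,\sigma)$, where
\[
Q=P(E)/N=(W/\R)\rtimes E',\qquad E'=E/U_0.
\]
The Lie algebra $\fe'$ of $E'$ is reductive. Let $S\subset E'$ be the connected subgroup with Lie algebra $[\fe',\fe']$. It is closed, being the identity component of the preimage of an algebraic subgroup. It acts trivially on $W/\R$, so it is normal in $Q$.

Let $\Gamma_1\subset\Gamma$ be the subgroup acting on $B$ by translations. It is discrete and normal in $E'$, so it commutes with $E'^0$. Thus $Q_1=(W/\R)\times\Gamma_1E'^0$ is open and normal of finite index in $Q$, and $Q_1/S$ is a quotient of the abelian group $\R^b\times\Gamma_1\times\R^d$. We apply Lemma~\ref{Lem:Reductive} with $\rho=d+2b$.
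\end{proof}

\subsection{Stratification of a model}

We can now run the induction.

\begin{thm}\label{Thm:Models}
For every model $E$ of size $(d,b)$, we have
\[
\ell\bigl(\Prim(P(E))\bigr)\le((d+1)!)^4\beta(d).
\]
If $E$ is of type~R, the same bound holds for $\ls$.
\end{thm}

\begin{proof}
Fix $b$, and let $L(d)$ be the supremum of the left-hand side over the models of size $(d,b)$. If $\fu_0=0$, Corollary~\ref{Cor:Terminal} gives the bound $\beta(d)$. This covers the case $d=0$. It is then enough to prove that
\begin{equation}\label{Eq:Rec}
L(d)\le(d+1)^4\max\bigl(L(d-1),\beta(d)\bigr).
\end{equation}
Assume that $\fu_0\ne0$, and let $\fz\subset\fu_0$ be a minimal non-zero $E$-invariant subspace. By nilpotency $[\fu_0,\fz]\ne\fz$, so $\fz$ is central in $\fu_0$. Corollary~\ref{Cor:Step} with $\mathcal A=\fz^*$ reduces \eqref{Eq:Rec} to the estimate
\[
\ell(\Pi_\xi)\le(d+1)^2\max\bigl(L(d-1),\beta(d)\bigr),\qquad\Pi_\xi=\Prim(P(E_\xi)\,|\,\xi),\quad\xi\in\fz^*.
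\]
If $\dim E^\xi<\dim E$, this follows from~\eqref{Eq:Descent}. Otherwise $E_\xi$ is open in $E$, the space $\fz$ is a line, and $\xi\ne0$. The model $E_\xi$ then has the same ideal $\fu_0$ as $E$. There are two cases.

Suppose first that some $E_\xi$-invariant abelian subalgebra $\fv\subset\fu_0$ strictly contains $\fz$. Take it minimal, so that $\fv/\fz$ is irreducible. Then
\[
\Pi_\xi=\Prim(P(E_\xi)\,|\,\mathcal A),\qquad\mathcal A=\{\eta\in\fv^*:\ \eta|_\fz=\xi\}.
\]
Every $\eta\in\mathcal A$ has a non-zero kernel, because $\dim\fv\ge2$. Corollary~\ref{Cor:Step} and~\eqref{Eq:Descent} give $\ell(\Pi_\xi)\le(d+1)^2L(d-1)$.

Suppose now that there is no such $\fv$. Then $\fz$ is the center of $\fu_0$. Let $\fz_2$ be the preimage of the center of $\fu_0/\fz$. By the Jacobi identity it commutes with $[\fu_0,\fu_0]$. Hence $\fz+(\fz_2\cap[\fu_0,\fu_0])$ is abelian and invariant, so it equals $\fz$. A non-zero ideal of the nilpotent algebra $\fu_0/\fz$ meets the center non-trivially, and we conclude that $[\fu_0,\fu_0]\subset\fz$. Thus $\fu_0$ is a Heisenberg algebra, possibly reduced to $\fz$. By the Stone--von Neumann theorem, exactly one $\pi\in\widehat{U_0}$ has central character $\xi$. It is fixed by $E_\xi$, and $\Pi_\xi=\Prim(P(E_\xi)\,|\,\pi)$. Corollary~\ref{Cor:Terminal} gives $\ls(\Pi_\xi)\le\beta(d)$. This proves~\eqref{Eq:Rec}.

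Type~R passes to closed subgroups and quotients, so the same induction can be carried out among models of type~R. We used Corollary~\ref{Cor:Step} for two affine spaces, with linear parts $\fz^*$ and $(\fv/\fz)^*$. Both are irreducible, so for these models both actions are isometric. All the estimates then hold for $\ls$.
\end{proof}

For $d=b=2n$ we have $\beta(d)=(2n+1)(6n+1)\le(2n+2)^4$. Theorem~\ref{Thm:Strat} therefore follows from Proposition~\ref{Prop:Model} and Theorem~\ref{Thm:Models}.

\section{Nuclear dimension and decomposition rank}\label{Sec:Nuc}

\subsection{Simple subquotients}

A noncommutative torus is an algebra $C^*(\Z^k,\sigma)$.

\begin{thm}[Poguntke~\cite{Poguntke}]\label{Thm:Poguntke}
Let $H$ be a connected Lie group. Every point of $\Prim(H)$ is locally closed, and the corresponding simple subquotient of $C^*(H)$ is stably isomorphic to $\C$ or to a simple infinite-dimensional noncommutative torus.
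\end{thm}

Such a torus is nuclear, has a unique tracial state and satisfies the universal coefficient theorem. It is approximately divisible~\cite{BKR}, hence $\mathcal Z$-stable~\cite{TW08}. We also need three results on a separable simple nuclear $\mathcal Z$-stable algebra $D$.
\begin{itemize}
\item One has $\dn D\le1$ \cite{CE,CETWW}.
\item If $D$ is unital and finite and satisfies the universal coefficient theorem, then $\dr D\le1$ \cite{CETWW,TWW}.
\item If $D$ has finitely many rays of extremal traces, every action $\alpha$ of a countable amenable group on $D$ is cocycle conjugate to $\alpha\otimes\mathrm{id}_{\mathcal Z}$ \cite{Szabo}. In particular the crossed product is $\mathcal Z$-stable.
\end{itemize}

\begin{lem}\label{Lem:Simple}
Let $G$ be a Lie group with finitely many components and $D$ a simple subquotient of $C^*(G)$. Then $\dn D\le1$. If $G$ is connected, then $\dr D\le1$.
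\end{lem}

\begin{proof}
The connected case follows from the results just quoted. In general, write $G$ as a quotient of $H\rtimes F$ as in Proposition~\ref{Prop:Model}, and put $A=C^*(H)$. The point of $\Prim(H\rtimes F)$ defined by $D$ lies over an orbit $O=F\mathfrak p\subset\Prim(A)$. Since $F$ is finite, no ideal in $O$ strictly contains another. As its points are locally closed, $O$ is discrete and locally closed. So $D$ is a subquotient of $A_O\rtimes F$, which is Morita equivalent to $A_{\{\mathfrak p\}}\rtimes F_{\mathfrak p}$.

If $A_{\{\mathfrak p\}}$ is stably isomorphic to $\C$, this crossed product is Morita equivalent to a finite-dimensional algebra, and $\dn D=0$. Otherwise it is nuclear and $\mathcal Z$-stable by the third result above. These properties are Morita invariant and pass to subquotients~\cite{TW07}, so $\dn D\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Nuc}]
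For a Lie group $G$ of dimension $n$ with finitely many components, Theorem~\ref{Thm:Strat}, Proposition~\ref{Prop:LengthDim} and Lemma~\ref{Lem:Simple} give $\dn C^*(G)<2c(n)$.

In the general case, $G$ acts on the discrete set $\widehat K$ with open stabilizers, hence with finite orbits. The isotypic projections decompose $C^*(G)$ as a $c_0$-sum indexed by these orbits. Fix $\tau\in\widehat K$ and let $K'$ be the common kernel of its conjugates. Then $G/K'$ is a Lie group, and the summand of $\tau$ is the part of $C^*(G/K')$ over the orbit of $\tau$. By Theorem~\ref{Thm:Mackey}(2), it is Morita equivalent to some $C^*(G_\tau/K,\sigma)$. This is a quotient of the $C^*$-algebra of $(G_\tau/K)_\sigma$, a Lie group of dimension $n+1$ with finitely many components. The bound $2c(n+1)$ thus holds for all the summands.
\end{proof}

\subsection{Decomposition rank and growth}

The obstruction to finite decomposition rank is the one already present in the $ax+b$ group.

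\begin{lem}\label{Lem:Isometry}
Let $G$ be a connected amenable Lie group which is not of type~R. Then $C^*(G)$ has a quotient $A$ such that $A^+$ contains a non-unitary isometry.
\end{lem}

\begin{proof}
Let $\mathfrak r$ be the radical of $\fg$. The ideal $\fn=[\fg,\mathfrak r]$ is nilpotent. By amenability, $\fg/\fn$ is the product of a compact semisimple algebra and the abelian algebra $\mathfrak r/\fn$. The eigenvalues of a derivation of $\fn$ are sums of its eigenvalues on $\fn/[\fn,\fn]$. Hence some $X\in\mathfrak r$ has an eigenvalue on $\fn/[\fn,\fn]$ which is not purely imaginary. The primary decomposition of this space under $X$ is $\fg$-invariant. So it has an irreducible quotient $V$ on which $X$ has no purely imaginary eigenvalue.

Divide $\fg$ by the kernel of $\fn\to V$. Then $\ad X$ takes its values in $V$ and is invertible there, so the quotient splits as $V\rtimes\ker(\ad X)$. Dividing further by the part of $\ker(\ad X)$ that acts trivially on $V$, we get a quotient $V\rtimes\mathfrak l$ with $\mathfrak l\subset\mathfrak{gl}(V)$. By Schur's lemma, the image of $\mathfrak r$ generates a field $\R$ or $\C$ in $\operatorname{End}(V)$. The connected linear group $L$ with Lie algebra $\mathfrak l$ is therefore of the form $L_c\times\exp(\R X)$ with $L_c$ compact. For a suitable Euclidean norm, $L_c$ acts by isometries and $\exp(tX)$ by a similarity of ratio $e^{\lambda t}$, with $\lambda\ne0$. The group $V\rtimes L$ has trivial center, so it is a quotient of $G$.

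Put $A=C^*(V\rtimes L)=C_0(V^*)\rtimes L$. Using radial functions of the variable $-\log|\xi|$ and the averaging projection of $L_c$, we embed $C_0((-\infty,+\infty])\rtimes\R$ in $A$, where $\R$ acts by translations. This algebra acts faithfully on $L^2(\R)$ and contains the compact operators. It therefore contains the Wiener--Hopf operators $\chi C_k\chi$, where $\chi$ is the indicator function of $[0,\infty)$ and $C_k$ is the convolution by $k\in L^1(\R)$. For $k(t)=2e^{-t}\chi(t)$, the operator $1-\chi C_k\chi$ is the identity on $L^2(-\infty,0)$ and shifts the Laguerre basis of $L^2(0,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Dr}]
Finite decomposition rank passes to quotients and implies quasidiagonality, so (1) implies~(2). Choose a compact normal subgroup $K$ such that $G/K$ is a Lie group. Then $G$ has polynomial growth if and only if $G/K$ is of type~R. The unitization of a quasidiagonal algebra contains no non-unitary isometry, so (2) implies (3) by Lemma~\ref{Lem:Isometry}.

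Assume (3). In the proof of Theorem~\ref{Thm:Nuc} we now have $G_\tau=G$, and the groups $(G/K)_\sigma$ are connected of type~R. The second assertions of Theorem~\ref{Thm:Strat}, Proposition~\ref{Prop:LengthDim} and Lemma~\ref{Lem:Simple} give $\dr C^*(G)<2c(\dim G/K+1)$.
\end{proof}

\section{Stable rank and real rank}\label{Sec:Ranks}

A column $a\in(A^+)^n$ is \emph{unimodular} if $a^*a=\sum a_i^*a_i$ is invertible. One has $\sr A\le n$ if the unimodular columns are dense~\cite{Rieffel83}. One has $\RR A\le n-1$ if the unimodular columns with self-adjoint entries are dense among the columns with self-adjoint entries~\cite{BP}. Bounds on these ranks pass to quotients and inductive limits. The link with nuclear dimension is the following criterion.

\begin{thm}[Robert~\cite{Robert}]\label{Thm:Robert}
A separable $C^*$-algebra of finite nuclear dimension is stable if and only if it has no non-zero bounded trace and no non-zero unital quotient.
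\end{thm}

\subsection{The ideal of infinite-dimensional representations}

Let $G$ be a connected Lie group, and let $G_{\rm ap}$ be its quotient by the common kernel of the finite-dimensional unitary representations. By the Freudenthal--Weil theorem \cite[16.4.6]{DixmierBook}, $G_{\rm ap}\cong\R^r\times C$ with $C$ compact and $r$ as in Theorem~\ref{Thm:Ranks}. Let $I_G$ be the kernel of $C^*(G)\to C^*(G_{\rm ap})$. Its spectrum consists of the infinite-dimensional irreducible representations of $G$.

\begin{prop}\label{Prop:Stable}
The ideal $I_G$ is stable.
\end{prop}

\begin{proof}
It has finite nuclear dimension by Theorem~\ref{Thm:Nuc}, so we can use Theorem~\ref{Thm:Robert}. A non-zero bounded trace would give a non-zero non-degenerate representation of $I_G$, hence a representation of $G$, generating a finite von Neumann algebra. By a theorem of Kadison and Singer~\cite{KS}, such a representation of a connected group factors through $G_{\rm ap}$. It then vanishes on $I_G$, which is absurd.

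If $I_G$ had a non-zero unital quotient, it would have a simple unital one. By Theorem~\ref{Thm:Poguntke}, this would be a corner in a matrix algebra over $\C$ or over a noncommutative torus. It would carry a tracial state, which we have just excluded.
\end{proof}

\begin{rem}
If $G$ is not amenable, the reduced algebra $C^*_{\rm r}(G)$ has no finite-dimensional representation, so it is a quotient of $I_G$. Thus the reduced $C^*$-algebra of a connected Lie group is stable exactly when the group is not amenable.
\end{rem}

\subsection{Ranks of an extension by a stable ideal}

Estimates of the following kind were proved for various ideals of type~I in \cite{Brown,Nistor}. See also~\cite{Thiel} for the real rank of extensions.

\begin{prop}\label{Prop:Ranks}
Let $A$ be a separable $C^*$-algebra and $I$ a stable ideal of finite nuclear dimension. Suppose that all irreducible representations of $A/I$ are finite-dimensional. Then
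\[
\sr A\le\max(2,\sr A/I),\qquad\RR A\le\max(1,\RR A/I).
\]
\end{prop}

\begin{proof}
We may assume that $I\ne0$. Let $n\ge2$, and let $a\in(A^+)^n$ satisfy $a^*a\ge\delta^2>0$ modulo $I$. It is enough to approximate $a$ by unimodular columns, with self-adjoint entries if those of $a$ are self-adjoint. Choose a continuous function $g\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,\delta^2/4]$ and to $0$ on $[\delta^2,\infty)$. Then $f=g(a^*a)$ belongs to $I$. We claim that for each $\varepsilon>0$ there is $x\in I^n$ with
\begin{equation}\label{Eq:Column}
x^*x=f^2,\qquad\|a^*x\|\le\varepsilon,\qquad\|fx_i\|\le\varepsilon\quad(1\le i\le n).
\end{equation}

Put $h=aa^*+f^21_n\in M_n(A^+)$ and $q=(\varepsilon^2-h)_+$. Consider the Hilbert $I$-module $\mathcal E=\overline{qI^n}$. Every $x\in\mathcal E$ satisfies $x^*hx\le\varepsilon^2x^*x$. So the claim follows if the module $I$ embeds isometrically in $\mathcal E$, by taking for $x$ the image of $f$.

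The algebra $D=\K(\mathcal E)=\overline{qM_n(I)q}$ has finite nuclear dimension. We show that it is stable. In a representation of $A^+/I$ of dimension $k$, the image of $h$ has rank at most $k<nk$, so the image of $q$ is not zero. Hence $q$ is full in $M_n(A^+/I)$. There are thus columns $y_1,\dots,y_m\in(A^+)^n$ and $e\in I$ such that $\sum y_j^*qy_j=1-e$. Since $I$ is stable, there is an isometry $s\in M(I)$ with $\|es\|<1$. The adjointable map
\[
T\colon I\to\mathcal E^m,\qquad Tz=\bigl(q^{1/2}y_jsz\bigr)_{1\le j\le m},
\]
has $T^*T=1-s^*es$ invertible. Therefore $I$ is isomorphic to an orthogonal summand of $\mathcal E^m$. Equivalently, $I$ is the corner of $M_m(D)$ cut by a multiplier projection, and this corner is full. A non-zero bounded trace or unital quotient of $D$ would give one for $M_m(D)$, and then for $I$. So $D$ is stable by Theorem~\ref{Thm:Robert}. Its multiplier algebra then contains $m$ isometries with orthogonal ranges, and $\mathcal E^m$ embeds isometrically in $\mathcal E$. The claim is proved.

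Let $0<t\le\delta/2$ and take $x$ as in~\eqref{Eq:Column} with $\varepsilon=t/4$. The element $R=a^*a+t^2f^2$ satisfies $R\ge t^2$, and
\[
(a+tx)^*(a+tx)\ge R-2t\varepsilon\ge R/2.
\]
So $a+tx$ is unimodular. Since $\|x\|\le1$, this proves the first inequality.

Suppose now that the $a_i$ are self-adjoint, and let $x'$ be the column with entries $x_i^*$. Then $\|x'\|\le\sqrt n$ and $\|x'f\|\le\sqrt n\,\varepsilon$. Let $v$ be a unit vector in a faithful unital representation of $A^+$, and put $\rho=\langle Rv,v\rangle^{1/2}\ge t$. Since $(1-f)^2\le4\delta^{-2}a^*a$, we have
\[
\|x'v\|\le\|x'fv\|+\|x'(1-f)v\|\le\sqrt n\,(1/4+2/\delta)\,\rho.
\]
It follows that
\[
\|(a+tx+tx')v\|\ge\bigl(2^{-1/2}-t\sqrt n\,(1/4+2/\delta)\bigr)\rho\ge t/2
\]
for all small $t$. The column $a+tx+tx'$ is then unimodular, its entries are self-adjoint, and its distance to $a$ is at most $t(1+\sqrt n)$.
\end{proof}

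\begin{proof}[Proof of Theorem~\ref{Thm:Ranks}]
Suppose first that $G$ is a Lie group. The algebra $C^*(G_{\rm ap})$ is a $c_0$-sum of algebras $M_k(C_0(\R^r))$, among which $k=1$ occurs. Its stable rank is $\lfloor r/2\rfloor+1$ and its real rank is $r$, see \cite{BE,Brown,Rieffel83}. Propositions~\ref{Prop:Stable} and~\ref{Prop:Ranks} give the upper bounds. The lower bounds come from this quotient and from Kaniuth's theorem that a connected group whose $C^*$-algebra has real rank zero is compact~\cite{Kaniuth}.

For a general connected group, $C^*(G)$ is the closure of the directed union of its direct summands $C^*(G/K)$, where $K$ is compact normal and $G/K$ is a Lie group. These Lie groups are non-compact and have the same $r$ as $G$, so the bounds carry over.

Finally, let $G$ be simply connected solvable of dimension at least $2$. Then $r=\dim\fg/[\fg,\fg]\ge1$, and it remains to see that $\sr C^*(G)\ne1$ when $r=1$. This lower bound goes back to~\cite{ST97}, and we recall why it holds. If $G$ is not of type~R, it follows from Lemma~\ref{Lem:Isometry}. Otherwise, put $\fn=[\fg,\fg]\ne0$ and take $X\in\fg\setminus\fn$. Then $X$ acts surjectively on $\fn/[\fn,\fn]$, so its eigenvalues there are purely imaginary and non-zero. Hence $G$ maps onto $\C\rtimes\R$, where $\R$ acts by rotations. Over a closed annulus in the dual of $\C$, we find the quotient $C([1,2]\times\T)\otimes\K$. Its stable rank is not one, because that of $C([1,2]\times\T)$ is not one~\cite{Rieffel83}.
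\end{proof}

\end{document}
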